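\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\sump}{\sideset{}{'}\sum}
\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
\newcommand{\br}[1]{\langle #1\rangle}

\title{The second moment of zeta functions of cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R42, 11M41, 11R16, 11E76}
\keywords{Cubic field, Dedekind zeta function, moments, Shintani zeta function, reflection theorem}

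\begin{document}

\begin{abstract}
We prove an asymptotic formula for the mean square of $\zeta_K(\frac12)$ as $K$ runs over the cubic fields ordered by discriminant. The main term has order $X(\log X)^3$, as predicted for a symplectic family, and the error term saves a power of $\log X$. The proof is unconditional. It twists the Shintani zeta function by a product of two Artin $L$-functions and treats the irreducible and reducible forms separately.
\end{abstract}

\maketitle

\section{Introduction}

The Dedekind zeta function of a cubic field $K$ of discriminant $D_K$ factors as $\zeta_K(w)=\zeta(w)L_K(w)$, where $L_K$ is an entire $L$-function of degree two, conductor $|D_K|$ and root number $1$. Ordered by discriminant, these $L$-functions are expected to form a symplectic family. The conjectures of Keating and Snaith \cite{KS} then predict that the sum of $L_K(\frac12)^k$ over $|D_K|\le X$ is asymptotic to an explicit multiple of $X(\log X)^{k(k+1)/2}$. For $k=2$ we know of no bound in the literature better than $X^{3/2-1/64+\epsilon}$, which comes from summing the subconvex estimate of Blomer and Khan \cite{BK}. This article proves the conjecture for $k=2$.

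Fields are counted up to isomorphism. Put
\[
\mathfrak a=\prod_p\Bigl(1-\frac1p\Bigr)^4\Bigl(\frac{1}{6(1-p^{-\frac12})^4}+\frac{1}{2(1-p^{-1})^2}+\frac{1}{3(1+p^{-\frac12}+p^{-1})^2}+\frac{1}{p(1-p^{-\frac12})^2}+\frac1{p^2}\Bigr).
\]

\begin{theorem}\label{main}
For $X\ge3$ and $\epsilon>0$,
\begin{align*}
\sum_{\substack{[K:\Q]=3\\0<D_K\le X}}L_K(\tfrac12)^2&=\frac{\mathfrak a}{288}X(\log X)^3+O_\epsilon\bigl(X(\log X)^{\frac{17}6+\epsilon}\bigr),\\
\sum_{\substack{[K:\Q]=3\\0<-D_K\le X}}L_K(\tfrac12)^2&=\frac{\mathfrak a}{96}X(\log X)^3+O_\epsilon\bigl(X(\log X)^{\frac{17}6+\epsilon}\bigr).
\end{align*}
\end{theorem}

Cyclic fields contribute $O(X^{7/8+\epsilon})$, so the same formulas hold for $S_3$-fields. On the way we prove the following upper bound.

\begin{theorem}\label{upper}
There is an absolute constant $A$ such that, for $X\ge3$ and $\frac12\le\RE w\le0.51$,
\[
\sum_{|D_K|\le X}|L_K(w)|^2\ll_\epsilon|w|^AX(\log X)^{3+\epsilon}.
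\]
\end{theorem}

The proof rests on a summation formula, Proposition \ref{summation}. Shintani's functional equation, followed by a reflection in Galois cohomology, turns the mean square of a Dirichlet polynomial of length $N$ over cubic rings of discriminant about $Y$ into a second moment over cubic fields of discriminant about $N^4/Y$. The approximate functional equation requires $N$ up to $Y^{1/2}$, where this transformation gains nothing. We obtain a gain by replacing each field with its many orders of a given $2$-power index. This gives Theorem \ref{upper}, and shows that the lengths within a power of $\log Y$ of $Y^{1/2}$ do not affect the main term. The shorter lengths are then evaluated by a sieve. Reducible forms appear on both sides of the formula. A square-root estimate for them would lose too many logarithms, so they receive a finer treatment in Section \ref{sec:red}.

\subsection{Related work}
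Jutila \cite{J} evaluated the first two moments for quadratic fields. Shankar, S\"odergren and Templier \cite{SST} proved that $\zeta_K(\frac12)<0$ for at least $X^{0.67}$ cubic fields, by a study of the first moment. Our extension of $L_K$ to cubic rings is theirs, except at imprimitive forms. Ahlquist \cite{Ah} recently showed under GRH that $L_K(\frac12)\ne0$ for at least $75\%$ of cubic fields. He applies the functional equation and then recovers the coefficients of $L_K$ on the dual side by a formula of Shankar and Thorne \cite{ST}. For the corresponding step we use Poisson summation in Galois cohomology, as developed by O'Dorney \cite{OD} to prove Ohno--Nakagawa and discriminant-reducing identities; see also \cite{AO}.

Enlarging a family before dualizing is an idea from Heath-Brown's quadratic large sieve \cite{HB}. Li \cite{Li} showed, for quadratic twists of a modular form, that enlarging by imprimitive objects makes the recursion a contraction. Our Section \ref{sec:upper} is modelled on his argument, and the truncation in Section \ref{sec:sieve} follows \cite{SY,Li}. The separate continuation of the reducible part of a Shintani zeta function goes back to Shintani \cite{S75}, and Hough and Lee \cite{HL} combine it with a twist and a sieve.

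\section*{Notation and conventions}

The symbol $\int_{(\sigma)}$ denotes the integral along the line of real part $\sigma$, divided by $2\pi i$, and $\tilde W$ is the Mellin transform of $W$. In a sum $\sum'$ over rings, algebras or classes of forms, each term is divided by the order of its automorphism group. The letter $c$ denotes an absolute constant that may change from line to line. It never depends on $\epsilon$ or on the parameters $A,B$ introduced below, although implied constants may.

Given $Y\ge3$, put $\eta=(100\log Y)^{-1}$ and $\br a=\min(1,\eta+|a|)$. Thus $\zeta(z)\ll|z|/\br{\IM z}$ when $\RE z-1\asymp\eta$. For $T\ge1$ we use two classes of test functions.
\begin{itemize}
\item $\mathcal H_\sigma(T)$ consists of the functions $h$ holomorphic on $\sigma\le\RE w\le7$ with $h(1)=0$ and $|h(w)|\le e^{-|\IM w|/T}$.
\item $\mathcal W(T)$ consists of the smooth $W$ supported in $[\frac14,2]$ with $W^{(j)}\ll_jT^j$. They satisfy $\tilde W(s)\ll_j(1+|\IM s|/T)^{-j}$ in vertical strips.
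\end{itemize}

\section{Review of $L$-functions}

There are $O(Z)$ cubic fields with $|D_K|\le Z$, of which $O(Z^{1/2})$ are cyclic. For $\RE w\ge\frac12$ the convexity bound gives $L_K(w)\ll|D_K|^{1/4+\epsilon}|w|$. If $K$ is cyclic then Burgess's bound gives $L_K(w)\ll|D_K|^{3/16+\epsilon}|w|^2$; see \cite[Chapters 5 and 12]{IK}. By \cite[Theorem 2]{HB}, for $\RE z\ge\frac12$,
\begin{equation}\label{HB}
\sum_{\chi}|L(z,\chi)|^4\ll Z^{1+\epsilon}|z|^2,
\end{equation}
where $\chi$ runs over the primitive quadratic characters of conductor at most $Z$. On summing over square factors, the same bound holds for the characters $\leg{4m}{\cdot}$ with $|m|\le Z$ and $m$ not a square.

Let $\gamma(w)$ be the gamma factor of $L_K$, which depends only on the sign of $D_K$. Then $|D_K|^{w/2}\gamma(w)L_K(w)$ is invariant under $w\mapsto1-w$. Define
\[
A_K(N,h)=\int_{(2)}L_K(w)h(w)N^{w-\frac12}\,dw .
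\]
Trivially $A_K(N,h)\ll TN^{3/2}$ for $h\in\mathcal H_{1/2}(T)$.

\begin{lemma}\label{afe}
Let $\frac12\le\RE w_0\le0.51$ and $T=1+|\IM w_0|$. Then
\[
L_K(w_0)=\sum_{w_*=w_0,\,1-w_0}|D_K|^{\frac{w_*-w_0}2}\int_0^{|D_K|^{1/2}}A_K(N,h_{w_*})N^{\frac12-w_*}\frac{dN}N,
\]
where
\[
h_{w_*}(w)=\frac{\gamma(w)w(1-w)}{\gamma(w_0)w_0(1-w_0)}e^{(w-w_*)^2}
\]
is $O(T^c)$ times an element of $\mathcal H_{1/2}(T)$.
\end{lemma}

\begin{proof}
Integrate the completed $L$-function against $w(1-w)e^{(w-w_0)^2}/(w-w_0)$ on $\RE w=2$, move to $\RE w=-1$ and apply the functional equation. Then write $|D_K|^{(w-w_*)/2}/(w-w_*)$ as $\int_0^{|D_K|^{1/2}}N^{w-w_*}\,dN/N$. The last claim is Stirling's formula.
\end{proof}

\begin{lemma}\label{exceptional}
For each $Y\ge3$ there is a set $\mathcal E$ of cubic fields such that
\[
\sum_{K\in\mathcal E}|L_K(w)|^2|D_K|^{-0.89}\ll Y^{1/100}|w|^c\qquad(\RE w\ge\tfrac12),
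\]
and such that $L_K(z)^{-1}\ll|z|(\log\log|D_K|)^2$ for $K\notin\mathcal E$ and $\RE z=1+2\eta$.
\end{lemma}

\begin{proof}
The non-Galois cubic fields of a given signature give distinct cuspidal representations of $\GL_2$ that satisfy the Ramanujan bound and share a gamma factor. By Kowalski and Michel \cite[Theorem 2]{KM}, the $L_K$ with $|D_K|\le Z$ have in total $O(U^cZ^{c(1-\sigma)})$ zeros in $\RE w\ge\sigma$, $|\IM w|\le U$, for $\sigma\ge\frac34$ and $U\ge2$. So for a small absolute $c_0>0$, only $O(Z^{1/4})$ of them vanish somewhere in the box $\RE w\ge1-c_0$, $|\IM w|\le2|D_K|^{c_0}$. Let $\mathcal E$ consist of these fields, the cyclic fields, and the fields with $|D_K|<Y^{1/100}$. The first claim follows from the convexity and Burgess bounds.

Let $K\notin\mathcal E$. The Borel--Carath\'eodory inequality gives $\log L_K\ll\log|D_K|$ in a slightly smaller box. For $|\IM z|\le|D_K|^{c_0}$, Perron's formula then shows that $\log L_K(z)$ differs by $O(1)$ from the part of its Dirichlet series with $p\le(\log|D_K|)^c$. Hence $L_K(z)^{-1}\ll(\log\log|D_K|)^2$. For larger $|\IM z|$ the trivial bound $\eta^{-2}$ is $O(|z|)$, since $|D_K|\ge Y^{1/100}$.
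\end{proof}

\section{Binary cubic forms and their rings}

Let $V$ be the space of binary cubic forms, with the action of $\GL_2$ twisted by $\det^{-1}$. Over $\Z$ or $\Z_p$, the orbits correspond to cubic rings, with the same discriminants and automorphisms; see \cite{BST}. An integral form $f$ of discriminant $D(f)\ne0$ gives an order in an \'etale cubic algebra $K$, and $D(f)=\ind(f)^2D_K$. The algebra is a field exactly when $f$ is irreducible. The condition $p\mid\ind(f)$ depends on $f$ modulo $p^2$ and has density $O(p^{-2})$. Multiplying $f$ by $k$ replaces its ring $R$ by $\Z+kR$.

There are six orbits on $V(\F_p)$. Define invariant functions on them by the following table.
\[
\begin{array}{c|cccccc}
&(111)&(12)&(3)&(1^21)&(1^3)&(0)\\\hline
\lambda&2&0&-1&1&0&p\\
\chi&1&-1&1&0&0&0\\
\nu&1&1&1&0&0&0\\
\tau&0&0&0&0&1&1\\
\delta&0&0&0&0&0&1\\
L_p(f;x)&\frac1{(1-x)^2}&\frac1{1-x^2}&\frac1{1+x+x^2}&\frac1{1-x}&1&1+px
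\end{array}
\]
Thus $\lambda+1$ counts the zeros of $f$ in $\mathbb P^1(\F_p)$, and $\chi=\leg{D(f)}p$. The value of such a function at an algebra means its value at the maximal order. Put $L_f(w)=\prod_pL_p(f;p^{-w})$, which is $L_K(w)$ when $\ind(f)=1$. Writing $L_p(f;x)=\sum_j\lambda_j(f)x^j$, we have
\begin{equation}\label{lambda}
\lambda_1=\lambda,\qquad\lambda_2=\lambda+\nu-p\delta,\qquad\lambda^2=\lambda+\chi+\nu+(p^2-p)\delta.
\end{equation}
In general $\lambda_i\lambda_j$ is a combination of $1,\lambda,\chi,\nu,\tau$ and $p\delta$ with coefficients $O((i+1)(j+1))$, apart from the case $i=j=1$ displayed above.

For $p\ge5$ identify $V(\F_p)$ with its dual by $[f,g]=f_4g_1-\frac13f_3g_2+\frac13f_2g_3-f_1g_4$, and put $\hat\theta(g)=p^{-4}\sum_f\theta(f)e^{2\pi i[f,g]/p}$. The next lemma is a form of Mori's formulas; see \cite{TT}.

\begin{lemma}\label{fourier}
For $p\ge5$,
\begin{gather*}
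\hat1=\delta,\qquad\hat\delta=p^{-4},\qquad\hat\lambda=p^{-1}\tau,\qquad\hat\tau=p^{-3}\lambda,\\
\hat\nu=p^{-2}\nu+(1-p^{-1})(\delta-p^{-2}),\qquad\hat\chi=\leg{-3}pp^{-2}\chi .
\end{gather*}
\end{lemma}

\begin{proof}
Let $l_P$ be a linear form vanishing at $P\in\mathbb P^1(\F_p)$. The forms vanishing at $P$ have annihilator $\F_pl_P^3$. Summing over $P$ gives $\hat\lambda$, and inversion gives $\hat\tau$. The plane of multiples of $l_P^2$ is its own annihilator, and the indicator functions of these planes sum to $1-\nu+p\delta$. This gives $\hat\nu$.

For $P\ne Q$, the forms vanishing at $P$ and $Q$ have annihilator $\F_pl_P^3+\F_pl_Q^3$. A form $g$ with $D(g)\ne0$ lies in this plane exactly when its Hessian, of discriminant $-3D(g)$, is a multiple of $l_Pl_Q$. A nonzero form in the plane with $D(g)=0$ is a multiple of $l_P^3$ or $l_Q^3$. Summing over ordered pairs, the transform of $\lambda^2+\lambda$ is
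\[
p^{-2}\bigl(\nu+\leg{-3}p\chi+2p\tau+(p^2-p)\delta\bigr).
\]
Now \eqref{lambda} gives $\hat\chi$.
\end{proof}

\subsection{Orders}
For an invariant function $\theta$ on $V(\Z_p)$ and an \'etale cubic algebra $K$ over $\Q_p$, put
\[
E_\theta(K)=\sum_{R\subset\mathcal O_K}\theta(R)[\mathcal O_K:R]^{-2s},\qquad u=p^{-2s},
\]
the sum being over orders. Datskovsky and Wright \cite[Theorem 6.1]{DW} proved that
\begin{equation}\label{DW}
E_1(K)=\frac{\prod_{\mathfrak p\mid p}(1+u^{\deg\mathfrak p})}{(1-u^2)(1-pu^3)}.
\end{equation}
Clearly $E_\delta=u^2E_1$, $E_\nu=\nu$ and $E_\chi=\chi$. A non-maximal order of type $(1^21)$ is the product of $\Z_p$ and a non-maximal quadratic order. These orders have generating function $ru/(1-u)$, where $r$ is the number of factors $\Q_p$ of $K$. The other non-maximal orders have type $(1^3)$ or $(0)$. Hence
\begin{equation}\label{Elambda}
E_\lambda=\lambda+\frac{ru}{1-u}+pu^2E_1,\qquad E_\tau=E_1-(1-\tau)-\frac{ru}{1-u}.
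\end{equation}

\subsection{Reflection}
Let $d$ be a fundamental discriminant or $1$, and let $\mathcal M_d$ be $\Z/3\Z$ twisted by $\leg d\cdot$. Its Cartier dual is $\mathcal M_{d'}$, where $d'=-3d$ or $-d/3$ is the discriminant of $\Q(\sqrt{-3d})$. Over $\Q$ or $\Q_p$, the \'etale cubic algebras whose quadratic resolvent is given by $d$ are the algebras $K_\alpha=K_{-\alpha}$ attached to the classes $\alpha\in H^1(\cdot,\mathcal M_d)$. Over $\Q$,
\[
\sump_{K\text{ of resolvent }d}G(K)=\frac1{2|H^0(\Q,\mathcal M_d)|}\sum_{\alpha\in H^1(\Q,\mathcal M_d)}G(K_\alpha).
\]
For a function $G_p$ on $H^1(\Q_p,\mathcal M_d)$, use the Tate pairing to define a function on $H^1(\Q_p,\mathcal M_{d'})$ by
\[
\mathcal FG_p(\beta)=|H^0(\Q_p,\mathcal M_d)|^{-1}\sum_\alpha G_p(\alpha)(\alpha,\beta).
\]
Suppose that each $G_p$ is even, and that almost all are the indicator function $\one_\ur$ of the unramified classes. Then
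\begin{equation}\label{poisson}
\sump_{K\text{ of resolvent }d}\ \prod_pG_p(K)=\frac1{|H^0(\mathbb R,\mathcal M_d)|}\sump_{K\text{ of resolvent }d'}\ \prod_p\mathcal FG_p(K).
\end{equation}
This is the Poisson formula of \cite{OD,AO}. Indeed, the two global groups embed in the adelic ones and are exact annihilators by Poitou--Tate duality. The constant is fixed by the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}.

Put $G_\theta(\alpha)=|D_{K_\alpha}/d|_p^s\,E_\theta(K_\alpha)$, and let $G'_\theta$ be the same function for $d'$.

\begin{lemma}\label{reflection}
For $p\ge5$ we have $\mathcal FG_\theta=G'_\theta$ if $\theta=1,\delta,\nu$, and
\[
\mathcal FG_\chi=\leg{-3}pG'_\chi,\qquad\mathcal FG_\tau=uG'_\lambda,\qquad\mathcal FG_\lambda=u^{-1}G'_\tau .
\]
\end{lemma}

\begin{proof}
If $p\mid d$ then all the cohomology groups vanish, $\mathcal F$ is the identity, and $K_0$ has type $(1^21)$. By \eqref{DW} and \eqref{Elambda},
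\[
G_1=\frac{1+u}{(1-u)(1-pu^3)},\qquad G_\lambda=\frac1{1-u}+pu^2G_1,\qquad G_\tau=G_1-\frac1{1-u}.
\]
So $G_\tau=uG_\lambda$, which proves this case.

Let $p\nmid d$. The classes with $K_\alpha$ of type $(1^3)$ are the ramified ones, with indicator function $\one_\ram$, and $|D_{K_\alpha}/d|_p^s=u$ for these. Also $\lambda=|H^0(\Q_p,\mathcal M_d)|\one_{\{0\}}-\one_\ur$ and $r=\lambda+\one_\ur$. By local duality, $\mathcal F$ preserves $\one_\ur$ and interchanges $\lambda$ and $\one_\ram$. Now \eqref{DW} and \eqref{Elambda} read
\begin{gather*}
G_1=\frac{(1+u^2)\one_\ur+u\lambda+u\one_\ram}{(1-u)(1-pu^3)},\\
G_\lambda=\frac{\lambda+u\one_\ur}{1-u}+pu^2G_1,\qquad G_\tau=G_1-\frac{\one_\ur+u\lambda}{1-u}.
\end{gather*}
Thus $\mathcal FG_1=G_1'$. The identities for $G_\tau$ and $G_\lambda$ both reduce to the formula for $(1-pu^3)G'_1$. Finally $G_\delta=u^2G_1$, $G_\nu=\one_\ur$ and $G_\chi=\leg dp\one_\ur$.
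\end{proof}

\section{Shintani zeta functions twisted by two $L$-functions}

Let $q_0$ be the product of the primes up to a sufficiently large absolute constant, and let $q$ be a squarefree multiple of $q_0$. Let $\phi=\prod_p\phi_p$, where $\phi_p$ is an invariant function on $V(\Z/p^{e_p}\Z)$ and almost all $\phi_p$ equal $1$. Here $e_p=2$ for $p\mid q$ and $e_p=1$ otherwise. Summing over $\GL_2(\Z)$-classes, put
\[
\xi^\pm(s,\phi)=\sump_{\pm D(f)>0}\phi(f)|D(f)|^{-s}.
\]
We use the following results of Shintani, F.~Sato, Wright and Datskovsky--Wright; see \cite{S72,DW}, \cite[Sections 4 and 8]{TT} and \cite[Theorem 2.4]{BTT}.

(i) The function $\xi^\pm(s,\phi)$ is holomorphic apart from simple poles at $1$ and $\frac56$, with polynomial growth in vertical strips. Its residue at $\frac56$ is a constant depending on the sign, times $\prod_p\mathcal B_p(\phi_p)$. Here $\mathcal B_p$ is the mean over $V(\Z_p)$ for the probability measure proportional to $|f(1,0)|_p^{-2/3}\,df$.

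(ii) If $\phi$ is defined modulo $\mathfrak m$, then
\[
\begin{pmatrix}\xi^+\\\xi^-\end{pmatrix}(1-s,\phi)=\mathfrak m^{4s}\frac{3^{6s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}\begin{pmatrix}\xi^+\\\xi^-\end{pmatrix}(s,\hat\phi).
\]
The normalized Fourier transform $\hat\phi=\prod\hat\phi_p$ lives on the dual lattice, which consists of the forms whose middle coefficients are divisible by $3$. It is extended by zero.

(iii) The part of $\xi^\pm(s,\phi)$ coming from irreducible forms is asymptotic to $\frac{\alpha^\pm}{s-1}\prod_p\int_{V(\Z_p)}\phi_p$ as $s\to1^+$, where $\alpha^+=\pi^2/72$ and $\alpha^-=\pi^2/24$. This follows from Davenport's count with congruence conditions \cite{BST}.

\begin{lemma}\label{fe}
For $\RE s>1$,
\[
\xi^\pm(1-s,\phi)=\sump_K\Delta_K^\pm(s)|D_K|^{-s}\prod_p\phi_p^\vee(K,s),
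\]
the sum being over \'etale cubic algebras. The factor $\Delta^\pm_K(s)$ depends on $K$ only through the sign of $D_K$. It is holomorphic and of polynomial growth for $\frac12\le\RE s\le3$, and vanishes at $s=1$. The function $\phi_p^\vee$ is linear in $\phi_p$ and depends on $K$ only through $K\otimes\Q_p$. It is holomorphic and $O(p^c\max|\phi_p|)$ for $\frac12\le\RE s\le3$. For $p\nmid q$, with $\kappa=p^{2s-1}$,
\begin{gather*}
1^\vee=E_1,\qquad\lambda^\vee=\kappa E_\lambda,\qquad\chi^\vee=\kappa^2\chi,\qquad\tau^\vee=\kappa^3E_\tau,\\
\delta^\vee=\kappa^2p^{-2}E_1,\qquad\nu^\vee=\kappa^2\nu+(1-p^{-1})(1-\kappa^2)E_1 .
\end{gather*}
\end{lemma}

\begin{proof}
Group the rings in $\xi^\pm(s,\hat\phi)$ by their algebra, and the algebras by their resolvent. This gives
\[
\xi^\pm(s,\hat\phi)=\sum_{\pm d>0}|d|^{-s}\sump_{K\text{ of resolvent }d}\ \prod_pG_{\hat\phi_p}(K).
\]
Each $G_{\hat\phi_p}$ is a power series in $u$, with constant term $\one_\ur$ for almost all $p$. So \eqref{poisson} applies to each coefficient of the inner Dirichlet series. We obtain the stated formula with
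\[
\phi_p^\vee(K,s)=p^{4e_ps}|D_K/d'|_p^{-s}\,\mathcal FG_{\hat\phi_p}(K),
\]
multiplied by $|d'/d|^s$ when $p=3$. The bound follows from \eqref{DW}, since the orders of the local cohomology groups and the valuations of $D_K$ are bounded. The list follows from Lemmas \ref{fourier} and \ref{reflection}.
\end{proof}

We now choose the twist. For $p\nmid q$ let $\psi_{p,i,j}=\lambda_i\lambda_j$. For $p\mid q$ let $\psi_{p,i,j}$, for $i,j\ge0$, be any invariant functions modulo $p^2$ with $|\psi_{p,i,j}|\le p^2(i+1)(j+1)$. Put
\begin{gather*}
\psi_p=\sum_{i,j\ge0}\psi_{p,i,j}\,p^{-iw_1-jw_2},\qquad\psi(f;w_1,w_2)=\prod_p\psi_p(f),\\
\mathcal A(w_1,w_2)=\prod_p\int_{V(\Z_p)}\psi_p .
\end{gather*}
Fix $A\ge2$ and $B\ge0$. We say that $\mathbf H(M,X_0)$ holds if, for all $Z\ge3$ and $\frac12\le\RE w\le0.51$,
\[
\sum_{Z/2<|D_K|\le Z}|L_K(w)|^2\le M|w|^AZ(\log Z)^B(1+Z/X_0),
\]
the sum being over cubic fields. The aim of this section is the following summation formula. Its implied constant does not depend on $M$ or $X_0$.

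\begin{proposition}\label{summation}
Assume $\mathbf H(M,X_0)$. Let $W\in\mathcal W(T)$, $h_1,h_2\in\mathcal H_{0.6}(T)$, $Y\ge3$ and $1\le N\le Y^{1/2}$. Put $\Theta=h_1(w_1)h_2(w_2)N^{w_1+w_2-1}$. Then
\begin{multline*}
\sump_{\substack{f\ \mathrm{irreducible}\\\pm D(f)>0}}W\Bigl(\frac{|D(f)|}Y\Bigr)\int_{(7)}\!\int_{(7)}\psi(f;w_1,w_2)\Theta\,dw_1dw_2\\
=\alpha^\pm\tilde W(1)Y\int_{(7)}\!\int_{(7)}\mathcal A(w_1,w_2)\Theta\,dw_1dw_2+O\bigl((qT)^c(\log Y)^\epsilon R\bigr),
\end{multline*}
where
\[
R=Y^{\frac56}N^{\frac13}+NY^{\frac12}(\log Y)^2+MT^AN^2(\log Y)^B\Bigl(1+\frac{N^4}{YX_0}\Bigr).
\]
\end{proposition}

We first compute the Euler factors. By linearity, $E_{\psi_p}$ and $\psi_p^\vee$ are defined. The natural variables for $\psi_p^\vee$ are $s$ and $z_i=w_i-2s+1$. For $E_{\psi_p}$ we take $z_i=w_i$. In both cases write $x=p^{-z_1}$ and $y=p^{-z_2}$.

\begin{lemma}\label{euler}
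(a) Let $K$ be a cubic field, $0.9\le\RE s\le3$ and $\RE z_i>\frac12$. Then $\prod_p\psi_p^\vee(K)$ continues to
\[
\frac{L_K(z_1)L_K(z_2)}{L_K(z_1+z_2)\zeta_K(2z_1)\zeta_K(2z_2)}H_K(s,z_1,z_2),
\]
where $H_K$ is holomorphic and $O(q^c(\log\log|D_K|)^c)$.

(b) Let $K=\Q\times F$, with $F$ of discriminant $d$. For $p\nmid q$, $\frac12\le\RE s\le3$ and $\RE z_i\ge1$, both $\psi_p^\vee(K)$ and $E_{\psi_p}(K)$ depend on $d$ only through $e=\leg dp$, and have the form
\begin{equation}\label{redfactor}
1+(2+e)u+(1+e)(x+y)+O(p^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
For $p\nmid q$ we have $\psi_p^\vee=\sum_{i,j}\kappa^{-i-j}(\lambda_i\lambda_j)^\vee x^iy^j$. By \eqref{lambda} and Lemma \ref{fe},
\begin{align*}
\lambda_2^\vee&=\kappa^2(\nu-E_1)+\kappa E_\lambda+(1-p^{-1})E_1,\\
(\lambda^2)^\vee&=\kappa^2(\nu+\chi)+\kappa E_\lambda+(1-p^{-1})E_1,
\end{align*}
and $(\lambda_i\lambda_j)^\vee\ll(i+1)(j+1)|\kappa|^3$ for $i+j\ge3$. Also $E_1=1+O(|u|)$ and $E_\lambda=\lambda+O(|u|)$ for $\RE s\ge\frac12$.

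In the range of (a) we have $|u|\le p^{-1.8}$ and $|\kappa|\ge p^{0.8}$, so
\[
\psi_p^\vee=1+\lambda(x+y)+(\nu+\chi)xy+(\nu-1)(x^2+y^2)+O(p^{-3/2}).
\]
By \eqref{lambda}, this is the Euler factor of the displayed quotient times $1+O(p^{-3/2})$ if $p\nmid D_K$, and times $1+O(p^{-1})$ if $p\mid D_K$. The primes dividing $q$ contribute $O(q^c)$.

In the range of (b), both factors equal $E_1+E_\lambda(x+y)+O(p^{-2})$. Moreover $\lambda(K)=1+e$, and $E_1=1+(2+e)u+O(p^{-2})$ by \eqref{DW}.
\end{proof}

The reducible algebras are handled by the next lemma, which is proved in Section \ref{sec:red}. Let $\Omega$ be the region $\frac12<\RE s\le3$, $1<\RE z_1,\RE z_2\le7$.

\begin{lemma}\label{reducible}
For each $p$ let $\Psi_p(d)$ be holomorphic on $\Omega$ and depend on $d$ only through its class in $\Q_p^\times/\Q_p^{\times2}$. Suppose that $\Psi_p(d)\ll p^c$ for $p\mid q$, and that for $p\nmid q$ it depends only on $e=\leg dp$ and has the form \eqref{redfactor}. Then the sum over reducible algebras
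\[
\mathcal R(s,z_1,z_2)=\sump_{\substack{K=\Q\times F\\\pm D_K>0}}|D_K|^{-s}\prod_p\Psi_p(D_K)
\]
continues to $\Omega$, with at most a simple pole at $s=1$ and with polynomial growth on vertical lines. If a function $\Phi$ satisfies, for every $j$,
\[
\Phi(t,y_1,y_2)\ll_j\Bigl(1+\frac{|t|+|y_1|+|y_2|}T\Bigr)^{-j}\prod_{i=1}^2(\br{y_i}+\br t),
\]
then
\[
\int_{\mathbb R^3}\bigl|\Phi\,\mathcal R(\tfrac12+\eta+it,1+2\eta+iy_1,1+2\eta+iy_2)\bigr|\,dt\,dy_1dy_2\ll(qT)^c(\log Y)^{2+\epsilon}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{summation}]
Let $\mathcal Z(s,w_1,w_2)=\sum'_{\pm D(f)>0}\psi(f;w_1,w_2)|D(f)|^{-s}$, and let $\mathcal Z_\red$ be its part coming from reducible forms. The left side of the proposition is
\[
\int_{(2)}\!\int_{(7)}\!\int_{(7)}\tilde W(s)Y^s(\mathcal Z-\mathcal Z_\red)\Theta\,dw_1dw_2\,ds .
\]
Expand $\mathcal Z$ as a Dirichlet series in $w_1,w_2$. Its coefficients are functions $\xi^\pm(s,\phi)$. In each term move $s$ to $\RE s=-2$, replace $s$ by $1-s$ and apply Lemma \ref{fe}. The resulting sums converge absolutely, since now $\RE s=3$ and $\RE z_i=2$. Lemma \ref{reducible} applies to $\mathcal Z_\red$ with $\Psi_p=E_{\psi_p}$, and there we move $s$ to $\RE s=\frac12+\eta$. By (iii) and dominated convergence, the two residues at $s=1$ differ by the main term. Four terms remain.

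\emph{The pole at $\frac56$.} For $p\nmid q$ we have $\mathcal B_p(\lambda)=p^{-1/3}$. Indeed, $p\mid f(1,0)$ with probability $p^{-1/3}$, and for fixed $f(1,0)$ the mean number of zeros other than $(1:0)$ is $1$. It follows that
\[
\prod_p\mathcal B_p(\psi_p)=\zeta(w_1+\tfrac13)\zeta(w_2+\tfrac13)\,O(q^c)
\]
for $\RE w_i>\frac23$. On $\RE w_i=\frac23+\eta$ each zeta function costs only $\log(1/\eta)$ after integration. This gives the first term of $R$.

\emph{The two reducible terms.} In the integral of $\mathcal Z_\red$ move $w_i=z_i$ to real part $1+2\eta$. The reducible part of the dual sum is
\begin{equation}\label{dual}
\int_{(3)}\!\int_{(2)}\!\int_{(2)}\tilde W(1-s)Y^{1-s}\sump_K\Delta_K^\pm(s)|D_K|^{-s}\prod_p\psi_p^\vee(K)\,\Theta\,dz_1dz_2\,ds,
\end{equation}
with $K$ reducible and $w_i=z_i+2s-1$. Here move $z_i$ to real part $1+2\eta$ and $s$ to real part $\frac12+\eta$. No pole is met, since $\Delta_K^\pm(1)=0$. In both integrals the powers of $Y$ and $N$ now have size $O(NY^{1/2})$. Since $h_i(1)=0$, we have $h_i(w_i)\ll(\br{\IM z_i}+\br{\IM s})e^{-|\IM w_i|/T}$. Lemma \ref{reducible} therefore gives the second term of $R$.

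\emph{The dual sum over fields.} This is \eqref{dual} with $K$ running over fields. Put $Y'=N^4/Y\le Y$. For each $K$ use Lemma \ref{euler}(a) to move $z_i$ to real part $\frac12+\eta$, and take $\RE s=0.9$ or $\RE s=3$. The factor $Y^{1-s}|D_K|^{-s}N^{w_1+w_2-1}$ then has size
\[
O\bigl(N^2|D_K|^{-1}(Y'/|D_K|)^{\RE s-1}\bigr).
\]
We also use $|L_K(z_1)L_K(z_2)|\le|L_K(z_1)|^2+|L_K(z_2)|^2$.

For $K$ in the set $\mathcal E$ of Lemma \ref{exceptional}, take $\RE s=0.9$ and bound the denominator in Lemma \ref{euler}(a) trivially, at a cost of $\eta^{-8}$. These fields contribute
\[
\ll(qT)^cN^2Y'^{-1/10}Y^{1/100}(\log Y)^8\ll(qT)^cNY^{1/2}.
\]
For $K\notin\mathcal E$, Lemma \ref{exceptional} and the bound $\zeta(z)^{-1}\ll|z|$ on $\RE z\ge1$ show that the denominator costs only $(|z_1z_2|\log\log|D_K|)^c$. Take $\RE s=0.9$ when $|D_K|$ lies in a dyadic range below $Y'$, and $\RE s=3$ otherwise. By $\mathbf H(M,X_0)$ these fields contribute
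\[
\ll(qT)^cMT^AN^2\sum_{Z\ \mathrm{dyadic}}\min\Bigl(\Bigl(\frac Z{Y'}\Bigr)^{\frac1{10}},\Bigl(\frac{Y'}Z\Bigr)^2\Bigr)(\log Z)^{B+\epsilon}\Bigl(1+\frac Z{X_0}\Bigr).
\]
This gives the third term of $R$.
\end{proof}

\section{The reducible forms}\label{sec:red}

This section proves Lemma \ref{reducible}. Put $z_3=2s$. The algebra of discriminant $d$ has weight $\frac12$, except that the weight is $\frac16$ for $d=1$. The term $d=1$ is $\zeta(z_1)^2\zeta(z_2)^2\zeta(z_3)^3O(q^c)$. Its contribution to the integral is bounded by integrating
\[
\br t^{-3}\prod_{i=1}^2\frac{\br{y_i}+\br t}{\br{y_i}^2}
\]
against a rapidly decaying weight, which gives $O((qT)^c\eta^{-2}\log^2\eta)$. We may therefore give every $d$ the same weight.

\subsection{Summing over the discriminant}
Write $d=d_0d_1$, where $d_0\mid4q$ and $d_1>0$ is squarefree and prime to $q$. Given $d_0$, the condition that $d$ be a discriminant and the values $\Psi_p(d)$ for $p\mid q$ depend only on $d_1$ modulo $4q$, up to squares. Hence $\mathcal R$ is a combination, with holomorphic coefficients of total size $O(q^c)$, of series
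\[
\mathcal Y=\sum_{d_1}\vartheta(d_1)d_1^{-s}\prod_{p\nmid q}\Psi_p(d_0d_1).
\]
Here $\vartheta$ is a real primitive character whose conductor $q^*$ divides $4q$.

For $p\nmid q$ write $\Psi_p=a_p\pm b_p$ when $e=\pm1$, and $\Psi_p=a_p'$ when $e=0$. By \eqref{redfactor}, both $a_p$ and $a_p'$ are $1+2u+x+y+O(p^{-2})$, and $b_p=u+x+y+O(p^{-2})$. Below, $n$ runs over squarefree integers prime to $q$, and $\chi_n=\vartheta\cdot\leg\cdot n$. This is a primitive character of conductor $q^*n$. Expanding the product and summing over $d_1$ first gives, for $\RE s>1$,
\[
\mathcal Y=\sum_n\leg{d_0}n\prod_{p\mid n}b_p\prod_{p\nmid qn}\bigl(a_p+a_p'\chi_n(p)p^{-s}\bigr).
\]
For $p\nmid qn$,
\[
a_p+a_p'\chi_n(p)p^{-s}=\frac{1+\varepsilon_p+\varepsilon_p'\chi_n(p)}{(1-u)(1-x)(1-y)(1-\chi_n(p)p^{-s})},
\]
with $\varepsilon_p,\varepsilon_p'\ll p^{-2}$ independent of $n$. By the choice of $q_0$ we have $|\varepsilon_p|\le\frac12$. Therefore $\mathcal Y=\zeta(z_1)\zeta(z_2)\zeta(z_3)\,\mathcal Y^*(0)\,O(q^c)$, where the last factor is holomorphic and
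\[
\mathcal Y^*(\varpi)=\sum_n\leg{d_0}n\frac{\beta(n)}{n^\varpi}L(s,\chi_n)\sum_rg(r)\chi_n(r).
\]
In this formula $\beta$ is multiplicative with $\beta(p)=p^{-z_1}+p^{-z_2}+p^{-z_3}+O(p^{-2})$. The function $g$ is multiplicative and supported on squarefree integers, with $g(p)=\varepsilon_p'/(1+\varepsilon_p)$ for $p\nmid q$ and $g(p)=-p^{-s}$ for $p\mid q$. In particular $g(r)\ll q^2r^{-3/2}$.

By \eqref{HB} the series $\mathcal Y^*(0)$ converges absolutely in $\Omega$, with polynomial growth. Its only pole is at $s=1$, from $n=1$ and trivial $\vartheta$. This proves the first assertion of the lemma.

\subsection{Separating the squares}
Now fix $\RE s=\frac12+\eta$ and $\RE z_i=1+2\eta$. Then $\mathcal Y^*(\varpi)$ is holomorphic for $\RE\varpi>-\eta/2$. Let $\gamma_n$ be the gamma factor of $\chi_n$. The functional equation gives
\[
L(s,\chi_n)=\sum_{s'=s,\,1-s}\int_{(0.6)}(q^*n)^{\frac{\xi-s}2}\frac{\gamma_n(\xi)}{\gamma_n(s)}L(\xi,\chi_n)e^{v^2}\frac{dv}v,\qquad\xi=s'+v,
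\]
with an additional $O(1)$ for the trivial character. The factor $\gamma_n$ depends on $n$ only through $\leg{-1}n$. Inserting $\frac12(1\pm\leg{-1}n)$, we may treat it as independent of $n$, at the cost of allowing either sign of $d_0$.

Suppose first that $\RE\varpi\ge1$. Insert this formula into $\mathcal Y^*(\varpi)$, expand $L(\xi,\chi_n)=\sum_k\chi_n(k)k^{-\xi}$, and put $\varrho=\varpi-\frac12(\xi-s)$. Under the integral we find the absolutely convergent sum
\begin{equation}\label{krn}
\sum_{k,r}\frac{\vartheta(kr)g(r)}{k^\xi}\sum_n\leg{d_0kr}n\frac{\beta(n)}{n^\varrho}.
\end{equation}
When $\RE\varpi>-\eta/2$ we have $\RE(z_i+\varrho)\ge0.7$. In this range the inner sum continues to $\prod_{i=1}^3L(z_i+\varrho,\leg{4d_0kr}\cdot)$ times a holomorphic function of size $O(q^c)$.

Consider the terms in which $d_0kr$ is not a square. Those with $kr=j$ have total coefficient $O(q^2j^{-1.09+\epsilon})$. By \eqref{HB} and H\"older's inequality their sum is holomorphic for $\RE\varpi>-\eta/2$. At $\varpi=0$ it contributes $O((q|sz_1z_2|)^c)$ to $\mathcal Y^*$. The remaining factor $\zeta(z_1)\zeta(z_2)\zeta(z_3)$ costs only $|\log\eta|^3$ after integration, so these terms are acceptable.

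If $d_0kr$ is a square then $k=k_0l^2$, where $k_0$ is the squarefree kernel of $d_0r$. For fixed $r$ the sum over $l$ and $n$ is an Euler product. Its factor at $p\nmid qr$ is
\[
1+\beta(p)p^{-\varrho}+\frac{p^{-2\xi}}{1-p^{-2\xi}}.
\]
After summing over $r$, the square part of \eqref{krn} is therefore
\[
\zeta(2\xi)\prod_{i=1}^3\zeta(z_i+\varrho)
\]
times a function that is holomorphic and $O(q^c)$ for $\RE\xi\ge\frac12$, $\RE(z_i+\varrho)\ge0.7$. Still with $\RE\varpi\ge1$, move $v$ to $\RE v=3\eta$, crossing no pole. On this line the integral is holomorphic for $\RE\varpi>-\eta/2$, so we may set $\varpi=0$. Every zeta function is then evaluated at a point whose real part exceeds $1$ by an amount $\asymp\eta$.

\subsection{Counting logarithms}
Put $b=\frac12\IM(\xi-s)$. Then $\IM\xi=t+2b$ and $\IM v=2\mu$, where $\mu=b$ if $s'=s$ and $\mu=b+t$ if $s'=1-s$. Up to a factor $(qT)^c$, it remains to integrate
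\[
\frac1{\br t\br{t+2b}\br{2t-b}\br\mu}\prod_{i=1}^2\frac{\br{y_i}+\br t}{\br{y_i}\br{y_i-b}}
\]
against a weight that decays rapidly in $t,b,y_1,y_2$ on the scale $T$. Let $\rho=\br t+\br b$. Since $\br b\le\br{y_i}+\br{y_i-b}$, each integral over $y_i$ is $O(T^c|\log\eta|\,\rho/\br b)$.

The five linear forms $b$, $t$, $t+2b$, $2t-b$, $b+t$ are pairwise independent. At any point, therefore, all but the smallest of them satisfy $\br\cdot\gg\rho$. Distinguishing according to whether $b$ is the smallest, we get
\[
\frac{\rho^2}{\br b^2\br t\br{t+2b}\br{2t-b}\br\mu}\ll\frac1{\br b^3}\Bigl(\frac1{\br t}+\frac1{\br{t+2b}}+\frac1{\br{2t-b}}+\frac1{\br{b+t}}\Bigr).
\]
The integral of the right side is $O(T^c\eta^{-2}|\log\eta|)$. The total is $O((qT)^c\eta^{-2}|\log\eta|^3)$, which proves Lemma \ref{reducible}. \qed

\section{Non-maximal orders, and proof of Theorem \ref{upper}}\label{sec:upper}

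By Lemma \ref{fourier} and \eqref{lambda}, the means of $\lambda$, $\lambda_2$ and $\lambda^2$ over $V(\Z_p)$ are $p^{-1}$, $1+O(p^{-1})$ and $1$ for $p\ge5$. So for $\RE w_i\ge0.4$,
\begin{equation}\label{mean}
\int_{V(\Z_p)}L_p(f;p^{-w_1})L_p(f;p^{-w_2})\,df=1+p^{-2w_1}+p^{-2w_2}+p^{-w_1-w_2}+O(p^{-1.2}).
\end{equation}

\begin{lemma}\label{block}
Assume $\mathbf H(M,X_0)$. Let $h\in\mathcal H_{1/2}(T)$, $Y\ge3$, $1\le N\le Y^{1/2}$, and let $P\ge1$ be a power of $2$. Then
\begin{multline*}
\sum_{Y/2<|D_K|\le Y}|A_K(N,h)|^2\ll T^c(P\log Y)^\epsilon\Bigl(P^5Y\log Y+P^2NY^{\frac12}(\log Y)^2\\
+P^{-1}MT^AN^2(\log Y)^B(1+Y/X_0)\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
For irreducible $f$, define $A_f^{(2)}(N)$ like $A_K(N,h)$, but using $L_f$ with its Euler factor at $2$ removed. Then
\[
A_K(N,h)=\sum_{j\ge0}\lambda_j(K)2^{-j/2}A_K^{(2)}(N/2^j),
\]
where $\lambda_j$ is taken at $p=2$. The terms with $N/2^j<1$ satisfy $A_K^{(2)}(N/2^j)\ll T$. By Minkowski's inequality it suffices to prove the lemma for $A^{(2)}_K(N)$.

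By \eqref{DW}, each $K$ has at least $P$ orders of index $P^3$. They have discriminant $P^6D_K$, and $A_f^{(2)}=A_K^{(2)}$ for each of them. Fix $W\ge0$ in $\mathcal W(1)$ with $W\ge1$ on $[\frac12,1]$. Then
\[
\sum_{Y/2<|D_K|\le Y}|A_K^{(2)}(N)|^2\le\frac3P\sump_{f\ \mathrm{irreducible}}W\Bigl(\frac{|D(f)|}{P^6Y}\Bigr)|A_f^{(2)}(N)|^2 .
\]
Apply Proposition \ref{summation} with $P^6Y$ in place of $Y$. Take $q=q_0$, $\psi_2=1$, $\psi_{p,i,j}=\lambda_i\lambda_j$ for $p>2$, $h_1=h$ and $h_2(w)=\overline{h(\bar w)}$. By \eqref{mean},
\[
\mathcal A=\zeta(2w_1)\zeta(2w_2)\zeta(w_1+w_2)\,O(1).
\]
On $\RE w_i=\frac12+\eta$, the integral in the main term is bounded by integrating $(\br{y_1}\br{y_2}\br{y_1+y_2})^{-1}$ against a rapidly decaying weight. It is therefore $O(T^c\eta^{-1}|\log\eta|)$, which gives the first term of the lemma. The first term of $R$ is at most $P^5Y$, and the other two give the remaining terms.
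\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Fix $0<\epsilon<\frac12$. The exponents $A$ and $B$ are chosen below. Given $X_0\ge1$, let $M$ be the least constant for which $\mathbf H(M,X_0)$ holds. It is finite by the convexity bound. We show that it is bounded independently of $X_0$.

Let $\frac12\le\RE w_0\le0.51$ and $T=1+|\IM w_0|$. In Lemma \ref{afe} the range $N<1$ contributes $O(T^c)$. For $1\le N\le|D_K|^{1/2}$ the factor $|D_K|^{(w_*-w_0)/2}N^{1/2-w_*}$ has modulus at most $1$. So for $|D_K|\le Y$,
\[
|L_K(w_0)|\le O(T^c)+\sum_{w_*}\int_1^{Y^{1/2}}|A_K(N,h_{w_*})|\frac{dN}N .
\]
Apply Minkowski's inequality and Lemma \ref{block} to each signature. This gives
\begin{multline*}
\sum_{Y/2<|D_K|\le Y}|L_K(w_0)|^2\\
\ll T^{c_1}(P\log Y)^\epsilon\Bigl(P^5Y(\log Y)^3+P^{-1}MT^AY(\log Y)^B(1+Y/X_0)\Bigr),
\end{multline*}
where $c_1\ge1$ is absolute. Take $A=13c_1$, $B=3+13\epsilon$ and $P\asymp P_0T^{2c_1}(\log Y)^{2\epsilon}$, with $P_0\ge1$. Dividing by $|w_0|^AY(\log Y)^B(1+Y/X_0)$ and taking the supremum over $Y$ and $w_0$, we obtain
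\[
M\le C\bigl(P_0^6+P_0^{-1/2}M\bigr),
\]
where $C$ depends only on $\epsilon$. With $P_0=\max(1,4C^2)$ this gives $M\le2CP_0^6$. Let $X_0\to\infty$ and sum over dyadic $Y$.
\end{proof}

From now on $\mathbf H(M,\infty)$ holds with $M\ll1$ and $B=3+\epsilon$. Taking $P\asymp(\log Y)^{1/3}$ in Lemma \ref{block}, we get, for fixed $h\in\mathcal H_{1/2}(1)$ and $1\le N\le Y^{1/2}$,
\begin{equation}\label{boundary}
\sum_{Y/2<|D_K|\le Y}|A_K(N,h)|^2\ll Y(\log Y)^{\frac83+\epsilon}.
\end{equation}

\section{Sieving to maximal orders, and proof of Theorem \ref{main}}\label{sec:sieve}

Fix the sign of the discriminant, let $X$ be large, and put $\eta=(100\log X)^{-1}$. Let $h=h_{1/2}$ be the function in Lemma \ref{afe} for $w_0=\frac12$, so that $h(\frac12)=1$. Put $N_0=X^{1/2}(\log X)^{-C_0}$, where $C_0$ is a large constant. For irreducible $f$ define the real number
\[
U_f=2\int_{(2)}L_f(w)\frac{h(w)}{w-\frac12}N_0^{w-\frac12}\,dw .
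\]
For a field $K$ with $X/2<|D_K|\le X$, Lemma \ref{afe} gives
\[
L_K(\tfrac12)-U_K=2\int_{N_0}^{|D_K|^{1/2}}A_K(N,h)\frac{dN}N.
\]
The interval $[N_0,X^{1/2}]$ has logarithmic length $C_0\log\log X$. So \eqref{boundary} and Minkowski's inequality give
\begin{equation}\label{difference}
\sum_{X/2<\pm D_K\le X}|L_K(\tfrac12)-U_K|^2\ll X(\log X)^{\frac83+\epsilon}.
\end{equation}
It remains to evaluate the mean square of $U_K$. We begin with the tail of the sieve.

\begin{lemma}\label{tail}
For $Q\ge1$,
\[
\sum_{k>Q}\ \sump_{\substack{f\ \mathrm{irreducible},\ k\mid\ind(f)\\|D(f)|\le2X}}U_f^2\ll X(\log X)^6Q^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $f$ have field $K$, index $j$ and content $m$, so that $m^2\mid j$. The Euler products $L_f$ and $L_K$ differ only at primes dividing $j$, and $|L_f(w)|\ll j^\epsilon m^{1/2}|L_K(w)|$ for $\RE w\ge\frac12$. Moving to $\RE w=\frac12+\eta$ and using the Cauchy--Schwarz inequality,
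\[
U_f^2\ll j^\epsilon m\,\eta^{-2}\int_{\RE w=\frac12+\eta}|L_K(w)|^2|h(w)|\,|dw| .
\]
By \eqref{DW}, $K$ has $O((j/m^2)^{1/3+\epsilon})$ orders of index $j$ and content $m$. So the sum of the contents of its orders of index $j$ is $O(j^{1/2+\epsilon})$. Each $f$ is counted for $O(j^\epsilon)$ values of $k$, and $|D_K|\le2X/j^2$. By Theorem \ref{upper} the sum is $\ll X(\log X)^6\sum_{j>Q}j^{-3/2+\epsilon}$.
\end{proof}

\begin{lemma}\label{short}
For $W\in\mathcal W(\log X)$,
\[
\sump_{\pm D_K>0}W\Bigl(\frac{|D_K|}X\Bigr)U_K^2=\frac{\alpha^\pm\mathfrak a}{24\zeta(2)}\tilde W(1)X(\log X)^3+O\bigl(X(\log X)^{2+\epsilon}\bigr),
\]
where $K$ runs over cubic fields.
\end{lemma}

\begin{proof}
Detect $\ind(f)=1$ by $\sum_{k\mid\ind(f)}\mu(k)$, and put $Q=(\log X)^{18}$. By Lemma \ref{tail} the terms with $k>Q$ contribute $O(X)$.

For squarefree $k\le Q$, apply Proposition \ref{summation} with $Y=X$, $N=N_0$, $T=\log X$ and $q=\operatorname{lcm}(q_0,k)$. Take $\psi_{p,i,j}=\lambda_i\lambda_j$, multiplied by the indicator function of $p\mid\ind(f)$ when $p\mid k$. Take $h_1=h_2=2h(w)/(w-\frac12)$, which is a constant multiple of an element of $\mathcal H_{0.6}(1)$. The error terms sum to
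\[
\ll(\log X)^{A+c}\bigl(X^{\frac56}N_0^{\frac13}+N_0X^{\frac12}+N_0^2\bigr),
\]
which is $O(X)$ when $C_0$ is large.

Let $\mathcal A_k$ be the Euler product in the main term. On $\RE w_i=\frac12+\eta$ its factor at $p\mid k$ is $O(p^{-2})$, so $\mathcal A_k\ll k^{-2+\epsilon}\eta^{-3}$ by \eqref{mean}. Completing the sum over $k$ therefore costs $O(X\eta^{-5}Q^{-1/2})=O(X)$. The complete sum $\sum_k\mu(k)\mathcal A_k$ is the product over $p$ of the integrals in \eqref{mean}, restricted to forms maximal at $p$. The restriction changes each integral by $O(p^{-2})$. With $w_1=\frac12+a$ and $w_2=\frac12+b$, the complete sum is thus
\[
\zeta(1+2a)\zeta(1+2b)\zeta(1+a+b)H(a,b),
\]
where $H$ is holomorphic and bounded for $\RE a,\RE b\ge-0.1$. The maximal forms of types $(111)$, $(12)$, $(3)$, $(1^21)$, $(1^3)$ have densities $(1-p^{-1})(1-p^{-2})$ times $\frac16$, $\frac12$, $\frac13$, $p^{-1}$, $p^{-2}$ respectively \cite{BST}. Hence $H(0,0)=\mathfrak a/\zeta(2)$.

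The main term is now
\[
\alpha^\pm\tilde W(1)X\int_{(1)}\!\int_{(1)}\frac{J(a,b)N_0^{a+b}}{a^2b^2(a+b)}\,da\,db,
\]
where $J$ is holomorphic and rapidly decaying for $\RE a,\RE b\ge-0.1$, and $J(0,0)=H(0,0)$. Write
\[
\frac{N_0^{a+b}}{a+b}=\frac1{a+b}+\int_1^{N_0}x^{a+b}\frac{dx}x.
\]
The first part contributes $O(1)$ to the double integral. In the second, moving $a$ and $b$ to real part $-0.1$ gives $J(0,0)(\log x)^2+O(1+\log x)$ for each $x$. So the double integral is $\frac13J(0,0)(\log N_0)^3+O((\log X)^2)$. Since $\log N_0=\frac12\log X+O(\log\log X)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{short} to a majorant and a minorant of the indicator function of $(\frac12,1]$, each with $\tilde W(1)=\frac12+O(1/\log X)$. Since $U_K^2\ge0$, this evaluates the sum of $U_K^2$ over $X/2<\pm D_K\le X$. By \eqref{difference} and the Cauchy--Schwarz inequality,
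\[
\sump_{X/2<\pm D_K\le X}L_K(\tfrac12)^2=\frac{\alpha^\pm\mathfrak a}{24\zeta(2)}\cdot\frac X2(\log X)^3+O\bigl(X(\log X)^{\frac{17}6+\epsilon}\bigr).
\]
Only cyclic fields have a weight other than $1$, and they contribute $O(X^{7/8+\epsilon})$ by Burgess's bound. Summing over dyadic ranges, and using $\alpha^+/\zeta(2)=\frac1{12}$ and $\alpha^-/\zeta(2)=\frac14$, completes the proof.
\end{proof}

\end{document}
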